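\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnonumber}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Poisson extension problem and $b$-symplectic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the Poisson extension problem in the negative. In every dimension $n\geq 4$ we exhibit a cubic Poisson germ with no compactly supported extension, and a polynomial germ that occurs on no closed Poisson manifold. A further, smooth example comes from the $b$-Gotay normal form. For real parts of holomorphic Poisson germs on $\CC^2$ with reduced zero set, we determine exactly which ones extend.
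\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In Poisson geometry there are few tools for passing from local to global. The Jacobi identity is nonlinear, so Poisson structures cannot be patched with a partition of unity. The most basic question of this kind is the \emph{Poisson extension problem}:
\begin{quote}
\emph{Given a Poisson structure near the origin of $\RR^n$, is there a compactly supported Poisson structure on $\RR^n$ with the same germ at the origin?}
\end{quote}
A positive answer would allow one to implant any Poisson singularity in any manifold of the right dimension. A weaker version asks only that the germ \emph{occur} on some closed Poisson manifold, meaning that it is isomorphic to the germ of that manifold at one of its points.

For $n\leq 3$ the answer is yes, because in these dimensions the product of a Poisson structure with a bump function is again Poisson. In arbitrary dimension, Cavalcanti and M\u{a}rcu\c{t} \cite{CM} proved that every Poisson structure with polynomial coefficients of degree at most two can be modified outside a ball so as to have compact support. We know of no earlier example of a germ for which either version of the problem fails.

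One of our counterexamples uses the $b$-Gotay theorem of Geudens and Zambon \cite{GZ}, which builds on Gotay's work \cite{Gotay}. It describes a $b$-symplectic structure near a coisotropic submanifold $C$ transverse to the degeneracy locus. The structure is a model on a vector bundle over $C$, determined by a closed $b$-two-form of constant rank on $C$, and this form can be prescribed at will. We use this freedom to prescribe behavior along the degeneracy locus that no closed Poisson manifold can accommodate, however singular it is elsewhere. The obstruction comes from the modular vector field \cite{Wmod}, whose flow exists for all time on a closed manifold.

\bigskip
\textbf{Main results.}
Both versions of the extension problem have a negative answer (see Theorem \ref{thm:cubic} and Corollary \ref{cor:fermat}).

\begin{thmnonumber}
Let $n\geq 4$.
\begin{enumerate}[a)]
\item There is a Poisson structure on $\RR^n$ with homogeneous cubic coefficients whose germ at the origin is not the germ of a compactly supported Poisson structure on $\RR^n$.
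\item There is a homogeneous polynomial Poisson structure on $\RR^n$, cubic if $n\geq 5$ and quartic if $n=4$, whose germ at the origin occurs on no closed Poisson manifold.
\end{enumerate}
\end{thmnonumber}

By the positive results recalled above, neither the dimension nor the degree in a) can be lowered.

\bigskip
A first counterexample is obtained in Section \ref{sec:real}, directly from the $b$-Gotay theorem. We write down a $b$-presymplectic form on $S^1\times S^2$ whose model is not isomorphic to an open subset of any closed Poisson manifold (Theorem \ref{thm:real}). Letting copies of this model accumulate at a point gives a smooth germ on $\RR^5$ that does not extend, although its Taylor series is zero.

In Section \ref{sec:complex} we study a complex $b$-symplectic structure resembling the simplest $b$-Gotay model, where the degeneracy locus is a single fiber of the vector bundle. We show that the linear coordinate on this fiber is intrinsic to the underlying real Poisson structure. On a closed manifold, a path of zeros along which this coordinate returns to its initial value must itself close up (Proposition \ref{prop:closed}). This yields the polynomial examples. It also gives a complete solution of both problems for the germs
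\[
\Pi_f:=f\,\partial_x\wedge\partial_z+\bar f\,\partial_{\bar x}\wedge\partial_{\bar z}
\]
on $\CC^2=\RR^4$, where $f$ is holomorphic and reduced (Theorem \ref{thm:class}).

\begin{thmnonumber}
The germ of $\Pi_f$ at the origin occurs on a closed Poisson manifold if and only if, in suitable holomorphic coordinates, the coefficient $f$ is one of
\[
1,\qquad x,\qquad \lambda xz\ \ (\lambda\in\CC^*),\qquad x^2-z^3,\qquad x(x-z^2),\qquad xz(x+z).
\]
It has a compactly supported extension to $\RR^4$ exactly in the first three cases.
\end{thmnonumber}

The extensions considered here are merely smooth, with no complex structure away from the given germ. The closing property is an instance of Palais' univalence condition for infinitesimal group actions \cite{Palais}. Rebelo \cite{Rebelo} used that condition to restrict the singularities of complete holomorphic vector fields, and Lemma \ref{lem:rebelo} below is his. The restriction of the modular vector field to a degeneracy locus is a well-known invariant \cite{Radko,GMP,GP}.

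\bigskip
Section \ref{sec:background} contains the material on modular vector fields and $b$-geometry on which the two constructions rest.

\section{Background on modular flows and $b$-geometry}\label{sec:background}

This section fixes conventions and isolates the one consequence of compactness that we use. All manifolds are Hausdorff and without boundary. On a Poisson manifold $(M,\Pi)$ we write $\{g,k\}=\Pi(dg,dk)$ and $H_g=\{g,\cdot\}$.

\subsection{The modular vector field}
\leavevmode
\vspace{0.15cm}

A positive smooth density $\mu$ on $M$ determines the \emph{modular vector field} $X_\mu$, given by $X_\mu(g)=\operatorname{div}_\mu(H_g)$. Its local flow preserves $\Pi$, and
\begin{equation}\label{eq:change}
X_{e^g\mu}=X_\mu-H_g,
\end{equation}
see \cite{Wmod}. At a zero $p$ of $\Pi$, the cotangent space is a Lie algebra with bracket $[d_pg,d_pk]=d_p\{g,k\}$. The divergence of a vector field at one of its zeros is the trace of its linearization, so
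\begin{equation}\label{eq:trace}
a(X_\mu(p))=\tr(\ad_a)\qquad\text{for all }a\in T_p^*M.
\end{equation}

\begin{defi}
A Poisson manifold is \emph{modular-complete} if at least one of its modular vector fields is complete.
\end{defi}

The support of $X_\mu$ is contained in that of $\Pi$. Hence $(M,\Pi)$ is modular-complete whenever $\Pi$ has compact support, in particular when $M$ is closed. On a modular-complete manifold, $X$ will denote a complete modular vector field and $\varphi_t$ its flow.

\begin{remark}\label{rem:product}
Let $W$ be a Poisson manifold, and let $B\subset\RR^l$ be an open ball around $0$ with the zero Poisson structure. Every modular vector field of $W\times B$ is tangent to $W\times\{0\}$ and restricts to a modular vector field of $W$. This is clear for a product density, and the general case follows from \eqref{eq:change}.
\end{remark}

We also need a standard criterion for a map to take values in one symplectic leaf.

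\begin{lemma}\label{lem:leaf}
Let $\psi\colon N\to (M,\Pi)$ be a smooth map from a connected manifold. Assume that the rank of $\Pi$ is constant on $\psi(N)$ and that $d\psi$ takes values in the image of $\Pi^\sharp$. Then $\psi$ is a smooth map into a single symplectic leaf.
\end{lemma}

\begin{proof}
By Weinstein's splitting theorem \cite{Wloc}, a neighborhood of $\psi(p)$ is a product $U\times Q$, where $U$ is a symplectic ball and the Poisson structure of $Q$ vanishes at the $Q$-component of $\psi(p)$. By the rank assumption, the image of $\Pi^\sharp$ at $\psi(p')$ equals $TU$ for all $p'$ near $p$. So the $Q$-component of $\psi$ is constant near $p$.
\end{proof}

\subsection{The degeneracy locus of a $b$-symplectic form}
\leavevmode
\vspace{0.15cm}

Let $W$ be a $2m$-manifold and $Z\subset W$ a hypersurface cut out transversely by a function $x$. A \emph{$b$-two-form} can be written as
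\[
\omega=\tilde\theta\wedge\frac{dx}{x}+\tilde\beta,
\]
with $\tilde\theta$ and $\tilde\beta$ smooth. It is a two-form on the bundle ${}^bTW$, whose sections are the vector fields tangent to $Z$. If it is closed and nondegenerate on ${}^bTW$, it is called \emph{$b$-symplectic}. It then defines a Poisson structure on $W$ by the rule $\iota_{H_g}\omega=-dg$.

Denote by $\theta$ and $\beta_x$ the pullbacks of $\tilde\theta$ and $\tilde\beta$ to $Z$. By \cite{GMP}, both are closed and $\theta\wedge\beta_x^{m-1}$ is a volume form. The symplectic leaves in $Z$ are the leaves of $\ker\theta$, equipped with the restriction of $\beta_x$. The form $\theta$ depends only on $\omega$, whereas $\beta_x$ also depends on the defining function:
\begin{equation}\label{eq:beta}
\beta_{e^gx}=\beta_x+d(g\theta).
\end{equation}

\begin{lemma}\label{lem:reeb}
Every modular vector field $X$ of $(W,Z,\omega)$ is tangent to $Z$. For a suitable defining function $x$, it satisfies $\theta(X)=1$ and $\iota_X\beta_x=0$ on $Z$.
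\end{lemma}

\begin{proof}
Every positive density equals $|x\,\omega^m|$ for some defining function $x$. On $W\setminus Z$ the modular vector field of $|\omega^m|$ vanishes, so \eqref{eq:change} gives $X=-H_{\log|x|}$. Thus $X(x)=0$, and
\[
\frac{dx}{x}=\iota_X\omega=\tilde\theta(X)\frac{dx}{x}+\iota_X\tilde\beta.
\]
Consequently $1-\tilde\theta(X)$ vanishes on $Z$, and $\iota_X\tilde\beta$ is a smooth multiple of $dx$.
\end{proof}

\subsection{The $b$-Gotay model}
\leavevmode
\vspace{0.15cm}

A submanifold of $(W,Z,\omega)$ is \emph{$b$-coisotropic} if it is coisotropic and transverse to $Z$. The pullback of $\omega$ to such a submanifold is \emph{$b$-presymplectic}, that is, closed and of constant rank as a $b$-form.

\begin{thm}[Geudens--Zambon {\cite[\S 2.3]{GZ}}]\label{thm:gotay}
Let $(C,Z_C,\omega_C)$ be $b$-presymplectic, and let $E\subset{}^bTC$ be the kernel of $\omega_C$.
\begin{enumerate}[a)]
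\item A neighborhood of the zero section in $E^*$ carries a $b$-symplectic form, degenerate along $E^*|_{Z_C}$, for which the zero section is $b$-coisotropic with induced form $\omega_C$.
\item Every $b$-coisotropic embedding of $(C,Z_C,\omega_C)$ is $b$-symplectomorphic to this one near $C$.
\end{enumerate}
\end{thm}

We call the neighborhood in a) the \emph{$b$-Gotay model} of $C$.

\begin{ex}\label{ex:line}
Take $C=\RR$ with coordinate $x$, with $Z_C=\{0\}$ and $\omega_C=0$. The model is the $b$-cotangent bundle of the line. In a suitable linear fiber coordinate $w$, its Poisson structure is $x\,\partial_w\wedge\partial_x$. The degeneracy locus is the fiber over $0$, and every modular vector field equals $\partial_w$ there. So on this fiber the Poisson structure determines $w$ up to an additive constant.
\end{ex}

\section{$b$-Gotay models and closed Poisson manifolds}\label{sec:real}

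We find a constraint on spheres in the degeneracy locus of a $b$-symplectic open subset of a closed Poisson manifold. The constraint involves only the pullback of the $b$-symplectic form to a hypersurface, so Theorem \ref{thm:gotay} lets us violate it. The outcome is Theorem \ref{thm:real}, from which we derive a first germ that does not extend.

\subsection{Spheres in the degeneracy locus}
\leavevmode
\vspace{0.15cm}

Let $(W,Z,\omega)$ be a $b$-symplectic $4$-manifold such that $Z$ has a defining function $x$. The plane field $\ker\theta$ on $Z$ is oriented by $\beta_x$.

\begin{defi}
The \emph{area} of a smooth map $j\colon S^2\to Z$ is $\int_{S^2}j^*\beta_x$. Its \emph{Euler number} is that of the oriented plane bundle $j^*\ker\theta$.
\end{defi}

By \eqref{eq:beta}, neither number depends on $x$.

\begin{prop}\label{prop:sphere}
Let $B\subset\RR^l$, $l\geq0$, be an open ball with the zero Poisson structure. Suppose that $W\times B$ is isomorphic to an open subset of a modular-complete Poisson manifold $M$. Then every map $j\colon S^2\to Z$ with Euler number zero has area zero.
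\end{prop}

\begin{proof}
Identify $W$ with $W\times\{0\}\subset M$. By Remark \ref{rem:product} and Lemma \ref{lem:reeb}, the complete vector field $X$ is tangent to $Z$, and we may assume that $\theta(X)=1$ and $\iota_X\beta_x=0$. Write $j^*\theta=dh$ and define
\[
\psi\colon S^2\to M,\qquad \psi(p)=\varphi_{-h(p)}(j(p)).
\]
This map may leave $W\times B$. Its derivative is
\begin{equation}\label{eq:dpsi}
d\psi(v)=d\varphi_{-h(p)}\big(dj(v)-\theta(dj(v))\,X\big),\qquad v\in T_pS^2.
\end{equation}
The vector in parentheses lies in $\ker\theta$, the tangent plane of the symplectic leaf through $j(p)$. Since each $\varphi_t$ is a Poisson diffeomorphism, Lemma \ref{lem:leaf} shows that $\psi$ maps into a single two-dimensional leaf $(L,\omega_L)$.

The maps $d\varphi_{-h(p)}$ identify $(j^*\ker\theta,\beta_x)$ with $(\psi^*TL,\omega_L)$ as symplectic vector bundles. Together with \eqref{eq:dpsi} and $\iota_X\beta_x=0$, this gives $\psi^*\omega_L=j^*\beta_x$.

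If the oriented surface $L$ is not a sphere, then $\pi_2(L)=0$. If it is a sphere, then the Euler number of $j$ equals $2\deg\psi$, so $\deg\psi=0$. In both cases $\psi$ is null-homotopic in $L$, and $\int_{S^2}\psi^*\omega_L=0$.
\end{proof}

\subsection{A $b$-presymplectic form on $S^1\times S^2$}
\leavevmode
\vspace{0.15cm}

Let $h\colon S^2\to[-1,1]$ be the height function of the unit sphere and $\sigma$ its area form. With $t\in\RR/2\pi\ZZ$, set
\begin{equation}\label{eq:C}
C=S^1\times S^2,\qquad Z_C=\{\sin t=0\},\qquad
\omega_C=dh\wedge\frac{dt}{\sin t}+(1+2h)\,\sigma.
\end{equation}
This $b$-form is closed. It vanishes nowhere, because $dh$ vanishes only at the two poles, where $1+2h$ takes the values $3$ and $-1$. As $C$ has dimension three, $\omega_C$ has constant rank two.

\begin{thm}\label{thm:real}
Let $W$ be a $b$-symplectic manifold in which \eqref{eq:C} is embedded $b$-coisotropically, and let $B$ be as in Proposition \ref{prop:sphere}. Then $W\times B$ is not isomorphic to an open subset of a modular-complete Poisson manifold. In particular, $W$ is not isomorphic to an open subset of a closed Poisson manifold.
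\end{thm}

\begin{proof}
By Theorem \ref{thm:gotay} b), after shrinking $W$ we may assume that it is the $b$-Gotay model. It has dimension four, and $x=\sin t$ is a defining function for $Z$. Let $j$ be the inclusion of the sphere $\{0\}\times S^2\subset C$ into $Z$. Since $\omega$ pulls back to $\omega_C$, we have
\[
j^*\theta=dh,\qquad j^*\beta_x=(1+2h)\,\sigma.
\]
So the area of $j$ is $4\pi$.

The generator of rotations around the vertical axis is annihilated by $dh$. It therefore defines a section of $j^*\ker\theta$, which vanishes only at the poles. At a pole, $dj$ is an isomorphism from the tangent plane of $S^2$ onto $\ker\theta$. By the signs of $1+2h$, it preserves the orientation at the north pole and reverses it at the south pole. Hence the two zeros have indices $+1$ and $-1$, and the Euler number of $j$ is zero. The result follows from Proposition \ref{prop:sphere}.
\end{proof}

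\begin{cor}\label{cor:flat}
There is a smooth Poisson germ at $0\in\RR^5$, vanishing to infinite order at $0$, that occurs on no modular-complete Poisson manifold.
\end{cor}

\begin{proof}
The kernel $E$ of $\omega_C$ is a trivial line bundle, since ${}^bTC\cong\RR\oplus TS^2$ and ${}^bTC/E$ are both orientable. So Theorem \ref{thm:gotay} a) provides a model $W=C\times(-2\delta,2\delta)$, whose Poisson structure we denote by $\Pi_W$.

Choose disjoint closed balls in $\RR^4\setminus\{0\}$ converging to the origin. In each of them embed $C\times(-2,2)$ as a tubular neighborhood of a hypersurface $S^1\times S^2$, and call the second coordinate $r$. Let $\chi(r)$ be a bump function supported in $(-1,1)$ and equal to $1$ near $0$. On the product of the $k$-th tubular neighborhood with $(-2\delta,2\delta)$, the bivector field $\chi(r)\Pi_W$ is Poisson. Extend it by zero to a Poisson structure $\Pi_k$ on $\RR^4\times(-2\delta,2\delta)$.

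Pick $\varepsilon_k>0$ such that $\varepsilon_k\Pi_k$ has $C^k$-norm at most $2^{-k}$ on $\RR^4\times[-\delta,\delta]$. The supports are disjoint, so $\sum_k\varepsilon_k\Pi_k$ is a smooth Poisson structure on $\RR^4\times(-\delta,\delta)$. It vanishes to infinite order at the origin. Every neighborhood of the origin contains an open set isomorphic to $(W',\varepsilon_k\Pi_W)\times B$, for some $k$, some neighborhood $W'$ of $C$ in $W$ and some interval $B$. Rescaling a Poisson structure by a nonzero constant does not affect modular-completeness, so Theorem \ref{thm:real} applies.
\end{proof}

\section{Complex $b$-symplectic structures and polynomial germs}\label{sec:complex}

We now take the coordinates $x$ and $w$ in Example \ref{ex:line} to be complex. The degeneracy locus becomes a complex line, and the modular flow accounts only for the real translations of $w$. The imaginary translations are also intrinsic, up to sign, but we have no control over their completeness. Proposition \ref{prop:closed} shows that one complete direction suffices to give an obstruction. From it we deduce the theorems of the introduction.

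\subsection{Elliptic zeros}
\leavevmode
\vspace{0.15cm}

We first describe the vector field $\partial_w$ in terms that make sense on any real Poisson manifold $(M^n,\Pi)$. The name below is borrowed from the elliptic Poisson structures of \cite{CG}.

\begin{defi}
A zero $p$ of $\Pi$ is \emph{elliptic} if there is a vector $V\in T_pM\otimes\CC$, linearly independent from $\bar V$, such that
\[
\det(\lambda-\ad_a)=\lambda^{n-2}\big(\lambda-a(V)\big)\big(\lambda-a(\bar V)\big)\qquad\text{for all }a\in T_p^*M.
\]
Such a $V$ is a \emph{root} at $p$. We denote by $\cR\subset TM\otimes\CC$ the set of all such pairs $(p,V)$, with the subspace topology.
\end{defi}

By unique factorization of polynomials, an elliptic zero has exactly two roots, $V$ and $\bar V$. Poisson diffeomorphisms preserve $\cR$. By \eqref{eq:trace}, every modular vector field $X$ satisfies
\begin{equation}\label{eq:XV}
X_p=V+\bar V.
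\end{equation}
We put $Y_V:=i(V-\bar V)$. This is a nonzero real vector, and $V=\frac12(X_p-iY_V)$.

\begin{ex}\label{ex:hol}
Let $f$ be holomorphic on an open subset of $\CC^2$. Let $p$ be a point with $f(p)=0$ and $d_pf\neq0$, so that $f\,\partial_x\wedge\partial_z$ is complex $b$-symplectic near $p$. For the real Poisson structure $\Pi_f$ we have
\[
d_p\{g,k\}=(g_xk_z-g_zk_x)\,df+(g_{\bar x}k_{\bar z}-g_{\bar z}k_{\bar x})\,d\bar f.
\]
Thus $\ad_{dg}$ takes values in the span of $df$ and $d\bar f$. These two covectors are eigenvectors, with eigenvalues $V_f(g)$ and $\bar V_f(g)$, where
\[
V_f:=f_z\,\partial_x-f_x\,\partial_z.
\]
So $p$ is an elliptic zero with root $V_f(p)$. For the model $x\,\partial_w\wedge\partial_x$, this root is $\partial_w$.
\end{ex}

We do not assume that the elliptic zeros form a submanifold. The next lemma provides all the regularity we need.

\begin{lemma}\label{lem:graph}
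Every point of $\cR$ has a neighborhood in $\cR$ that is contained in the graph of a smooth complex vector field, defined on an open subset of $M$.
\end{lemma}

\begin{proof}
Fix $(p,V)\in\cR$, a modular vector field $X$ and coordinates around $p$. On the whole chart, define a smooth symmetric tensor by
\[
G^{jk}=X^jX^k-2\sum_{r,s}\partial_r\Pi^{js}\,\partial_s\Pi^{kr}.
\]
For $(q,V')\in\cR$ and $a\in T_q^*M$, equation \eqref{eq:XV} gives
\begin{align*}
G(a,a)&=a(X)^2-2\tr(\ad_a^2)\\
&=\big(a(V')+a(\bar V')\big)^2-2a(V')^2-2a(\bar V')^2=a(Y_{V'})^2.
\end{align*}
Hence $G_q=Y_{V'}\otimes Y_{V'}$. Choose a constant one-form $a$ with $a(Y_V)>0$. The vector field $Y=G(a,\cdot)/\sqrt{G(a,a)}$ is smooth near $p$. It equals $Y_{V'}$ at $q$ whenever $a(Y_{V'})>0$, which holds for $(q,V')$ close to $(p,V)$. So $\frac12(X-iY)$ is the required vector field.
\end{proof}

\subsection{Root paths and their periods}
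\leavevmode
\vspace{0.15cm}

The next definition continues the fiber coordinate $w$ along paths of elliptic zeros.

\begin{defi}
A \emph{root path} is a continuous path $(c,V)\colon[s_0,s_1]\to\cR$ such that $c$ is piecewise smooth and
\[
\dot c=\dot w\,V+\overline{\dot w\,V}
\]
for a piecewise smooth function $w\colon[s_0,s_1]\to\CC$. We call $w$ a \emph{development} of the path, and $w(s_1)-w(s_0)$ its \emph{period}.
\end{defi}

A development is unique up to an additive constant, since $V$ and $\bar V$ are independent. If $w=w_1+iw_2$ with $w_1,w_2$ real, the equation reads
\begin{equation}\label{eq:real}
\dot c=\dot w_1\,X+\dot w_2\,Y_V.
\end{equation}

\begin{prop}\label{prop:closed}
In a modular-complete Poisson manifold, every root path with period zero is a closed path in $\cR$.
\end{prop}

\begin{proof}
Let $(c,V)\colon[0,1]\to\cR$ have a development $w=w_1+iw_2$ with $w(0)=w(1)=0$. The idea is to remove $w_1$ with the modular flow, which leaves a path moving back and forth along a single curve.

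\vspace{0.2cm}
\noindent\textit{Step 1.} Since $\varphi_t$ is a Poisson diffeomorphism for every $t\in\RR$, the formula
\[
s\mapsto\big(\varphi_{-w_1(s)}(c(s)),\ d\varphi_{-w_1(s)}(V(s))\big)
\]
defines a path in $\cR$. It has the same endpoints as $(c,V)$. By \eqref{eq:real}, its first component has velocity
\[
d\varphi_{-w_1}(\dot c-\dot w_1X)=\dot w_2\,d\varphi_{-w_1}(Y_V).
\]
So it is a root path with development $iw_2$. We may therefore assume that $w_1=0$.

\vspace{0.2cm}
\noindent\textit{Step 2.} Call a root path $\gamma\colon J\to\cR$, defined on a compact interval $J$, \emph{vertical} if it has the development $u\mapsto iu$.

\begin{claim*}
Two vertical root paths that agree at one parameter value agree on the intersection of their domains.
\end{claim*}

\noindent
The set where they agree is closed, because $\cR$ is Hausdorff. Near a parameter value in this set, both paths lie in the graph of one smooth complex vector field $\tilde V$, by Lemma \ref{lem:graph}. Their projections to $M$ are then integral curves of the smooth vector field $Y_{\tilde V}$ through the same point. So the set is also open in the intersection of the domains, which is an interval. \hfill$\bigtriangleup$

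\vspace{0.2cm}
Subdivide $[0,1]$ into consecutive closed intervals $I_1,\dots,I_N$ such that $(c,V)$ maps each $I_k$ into the graph of a smooth complex vector field $\tilde V_k$. On $I_k$ we have $\dot c=\dot w_2\,Y_{\tilde V_k}(c)$. A solution of this equation is an integral curve of $Y_{\tilde V_k}$ reparametrized by $w_2$. Hence
\[
(c,V)|_{I_k}=\gamma_k\circ w_2
\]
for a vertical root path $\gamma_k\colon w_2(I_k)\to\cR$.

The paths $\gamma_k$ and $\gamma_{k+1}$ agree at the value of $w_2$ at the common endpoint of $I_k$ and $I_{k+1}$. By the claim and induction, the $\gamma_k$ glue to one vertical root path $\gamma\colon w_2([0,1])\to\cR$ with $(c,V)=\gamma\circ w_2$. Since $w_2(0)=w_2(1)$, the path is closed.
\end{proof}

Applying the proposition to the reverse of one path followed by another, we obtain:

\begin{cor}\label{cor:same}
In a modular-complete Poisson manifold, two root paths with the same initial point in $\cR$ and the same period have the same final point.
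\end{cor}

\subsection{Cubic germs in dimension at least five}
\leavevmode
\vspace{0.15cm}

We replace $\partial_w$ in the complex $b$-Gotay model by a quadratic vector field with multivalued solutions. For $n\geq5$, write $\RR^n=\CC\times\CC\times\RR^{n-4}$ with coordinates $(x,z,y_1,\dots,y_{n-4})$, and set
\begin{equation}\label{eq:cubic}
T=z^2\partial_z+iz\,y_1\partial_{y_1},\qquad
\Pi=T\wedge x\partial_x+\bar T\wedge\bar x\partial_{\bar x}.
\end{equation}
The vector fields $T$, $\bar T$, $x\partial_x$ and $\bar x\partial_{\bar x}$ commute pairwise. So $\Pi$ is a real Poisson structure, and its coefficients are homogeneous cubic polynomials.

\begin{thm}\label{thm:cubic}
The germ of \eqref{eq:cubic} at the origin occurs on no modular-complete Poisson manifold. In particular it occurs on no closed Poisson manifold, and it has no compactly supported extension.
\end{thm}

\begin{proof}
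The bivector field $\Pi$ vanishes on $\{x=0\}$, and at these points
\[
d\{g,k\}=\big(T(g)k_x-g_xT(k)\big)\,dx+\big(\bar T(g)k_{\bar x}-g_{\bar x}\bar T(k)\big)\,d\bar x.
\]
So $\ad_{dg}$ takes values in the span of $dx$ and $d\bar x$, which are eigenvectors with eigenvalues $T(g)$ and $\bar T(g)$. Hence each point with $x=0$ and $z\neq0$ is an elliptic zero with root $T$.

For $\varepsilon>0$ and $s\in[0,2\pi]$, consider the path $c$ given by
\[
z=\varepsilon e^{is},\qquad y_1=\varepsilon e^{-2s},
\]
with all other coordinates zero. Put $w=-1/z$, so that $\dot w=i/z$. Then
\[
\dot w\,T+\overline{\dot w\,T}=iz\,\partial_z-i\bar z\,\partial_{\bar z}-2y_1\partial_{y_1}=\dot c.
\]
Thus $(c,T)$ is a root path with period zero, and it is not closed. For small $\varepsilon$ it lies in any given neighborhood of the origin. The theorem follows from Proposition \ref{prop:closed}.
\end{proof}

\subsection{Holomorphic germs on $\CC^2$}
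\leavevmode
\vspace{0.15cm}

Let $f$ be a nonzero holomorphic germ at $0\in\CC^2$. We assume that it is \emph{reduced}, i.e.\ not divisible by the square of a non-unit. We call $f$ and $f_0$ \emph{equivalent} if a biholomorphism fixing the origin takes $f\,\partial_x\wedge\partial_z$ to $f_0\,\partial_x\wedge\partial_z$.

\begin{thm}\label{thm:class}
Let $f$ be a reduced holomorphic germ.
\begin{enumerate}[a)]
\item The germ of $\Pi_f$ at the origin occurs on a closed Poisson manifold if and only if $f$ is equivalent to one of
\begin{equation}\label{eq:list}
1,\quad x,\quad \lambda xz\ \ (\lambda\in\CC^*),\quad x^2-z^3,\quad x(x-z^2),\quad xz(x+z).
\end{equation}
The same holds with ``modular-complete'' in place of ``closed''.
\item It is the germ of a compactly supported Poisson structure on $\RR^4$ if and only if $f$ is equivalent to $1$, $x$ or $\lambda xz$.
\end{enumerate}
\end{thm}

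Since $f$ is reduced, $df\neq0$ on the curve $\{f=0\}$ in a punctured neighborhood of the origin. The vector field $V_f$ is tangent to this punctured curve, and its dual one-form is
\[
\eta=\frac{dx}{f_z}=-\frac{dz}{f_x}.
\]
By Example \ref{ex:hol}, every piecewise smooth path $c$ in the punctured curve gives a root path $(c,V_f)$, with period $\int_c\eta$.

The proof of the theorem uses two known lemmas, whose short proofs we include. The first is due to Rebelo \cite{Rebelo}.

\begin{lemma}\label{lem:rebelo}
Let $\eta$ be a holomorphic one-form on a punctured disc, with a pole of order $m\geq2$ at the center. If every path $c$ in the punctured disc with $\int_c\eta=0$ is closed, then $m=2$ and the residue of $\eta$ vanishes.
\end{lemma}

\begin{proof}
Write $\eta=\tau^{-m}g(\tau)\,d\tau$ with $g(0)\neq0$. The integral of $\eta$ over the path $s\mapsto\tau_0e^{s\zeta}$, $s\in[0,1]$, equals $\tau_0^{1-m}P(\tau_0,\zeta)$, where
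\[
P(\tau_0,\zeta)=\int_0^\zeta e^{(1-m)v}g(\tau_0e^v)\,dv.
\]
The function $P(0,\cdot)$ has a simple zero at $\zeta_0=2\pi i/(m-1)$. So for small $\tau_0\neq0$ there is $\zeta$ close to $\zeta_0$ with $P(\tau_0,\zeta)=0$. By hypothesis $e^\zeta=1$, which forces $m=2$ and $\zeta=2\pi i$. The path is then a circle around the center, so the residue is zero.
\end{proof}

The second is part of Arnold's classification of planar Poisson structures \cite{Arnold}.

\begin{lemma}\label{lem:arnold}
Give $x$ and $z$ positive integer weights $p$ and $q$. Let $f_0$ be a weighted homogeneous polynomial of degree $d$, and put $\delta=d-p-q$. Let $u$ be a unit such that $u-u(0)$ contains no monomial of weighted degree $\delta$. Then $f_0/u$ is equivalent to $f_0/u(0)$. If $\delta\neq0$, it is also equivalent to $f_0$.
\end{lemma}

\begin{proof}
Let $\Omega=dx\wedge dz/f_0$ and $\mathcal E=px\partial_x+qz\partial_z$. For a holomorphic function $b$ we have $\mathcal L_{b\mathcal E}\Omega=(\mathcal E(b)-\delta b)\,\Omega$. The equation $\mathcal E(b)-\delta b=u-u(0)$ is solved by dividing Taylor coefficients by nonzero integers, so it has a convergent solution.

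Put $u_t=u(0)+t(u-u(0))$ for $t\in[0,1]$. The vector field $\xi_t=-(b/u_t)\mathcal E$ vanishes at the origin and satisfies
\[
\mathcal L_{\xi_t}(u_t\Omega)+\frac{d}{dt}(u_t\Omega)=0.
\]
Its time-one flow therefore pulls $u\Omega$ back to $u(0)\Omega$, which proves the first assertion. The second follows because the map $(x,z)\mapsto(\kappa^px,\kappa^qz)$ multiplies $\Omega$ by $\kappa^{-\delta}$.
\end{proof}

\begin{proof}[Proof of item a) of Theorem \ref{thm:class}]
The anticanonical bundle of $\CC P^2$ is $\mathcal O(3)$. So for each polynomial $f_0$ in \eqref{eq:list}, the bivector field $f_0\,\partial_x\wedge\partial_z$ extends holomorphically to $\CC P^2$, and the germ of $\Pi_{f_0}$ occurs on a closed manifold.

Conversely, assume that the germ of $\Pi_f$ occurs on a modular-complete manifold. Let $\nu$ be the order of vanishing of $f$ at the origin. If $\nu\leq1$, then in suitable coordinates $f$ is a unit times $1$ or $x$. Lemma \ref{lem:arnold} then applies with $p=q=1$ and $\delta<0$.

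Now let $\nu\geq2$, and parametrize each branch of $\{f=0\}$ injectively by a coordinate $\tau$ on a disc. By Proposition \ref{prop:closed} and Lemma \ref{lem:rebelo}, on each branch the pole order $m$ of $\eta$ is at most two, and the residue vanishes if $m=2$.

\begin{claim*}
In suitable coordinates $f=f_0/u$, where $u$ is a unit and $f_0$ is one of $xz$, $x^2-z^3$, $x(x-z^2)$ and $xz(x+z)$.
\end{claim*}

\noindent
Consider a branch of multiplicity $e$, and choose linear coordinates such that $z$ has order $e$ in $\tau$. Then $dz$ has order $e-1$, while $f_x$ has order at least $e(\nu-1)$. Therefore
\[
2\geq m\geq e(\nu-2)+1,
\]
and $\nu\leq3$.

If $\nu=3$, every branch has $e=1$, so there are three smooth branches. Take one of them to be $\{x=0\}$ and write $f=xf_1$. Then $m$ is the order of $f_1(0,z)$, which is the sum of the intersection numbers of this branch with the other two. Hence the branches are pairwise transverse. We can make two of them the coordinate axes, and then reparametrize $z$ so that the third is $\{x+z=0\}$.

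If $\nu=2$, the Morse lemma with parameters gives coordinates in which $f$ is a unit times $x^2-z^k$, with $k\geq2$. For $k$ even, the branches $(\pm\tau^{k/2},\tau)$ have $m=k/2$. For $k$ odd, the branch $(\tau^k,\tau^2)$ has $m=k-1$. So $k\in\{2,3,4\}$. After a further change of coordinates, these are the first three cases of the claim. \hfill$\bigtriangleup$

\vspace{0.2cm}
It remains to check the hypothesis of Lemma \ref{lem:arnold} in each case.
\begin{itemize}
\item For $xz$, take weights $(1,1)$. Then $\delta=0$ and the hypothesis holds. We obtain $\lambda xz$ with $\lambda=1/u(0)$.
\item For $x^2-z^3$, take weights $(3,2)$. Then $\delta=1$, and there is no monomial of degree one.
\item For $x(x-z^2)$, take weights $(2,1)$. Then $\delta=1$, and the only monomial of degree one is $z$. On the branch $\{x=0\}$ we have $\eta=u\,dz/z^2$. The vanishing of the residue says that $u_z(0)=0$.
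\item For $xz(x+z)$, take weights $(1,1)$. Then $\delta=1$. On the branches $\{x=0\}$ and $\{z=0\}$ we have $\eta=-u\,dz/z^2$ and $\eta=u\,dx/x^2$ respectively. Hence $u_z(0)=u_x(0)=0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of item b) of Theorem \ref{thm:class}]
The existence statement is a special case of the theorem of \cite{CM}, and we recall the argument. The Poisson structure $\Pi_{\lambda xz}$ is invariant under dilations. Identify $\RR^4\setminus\{0\}$ with $\RR\times S^3$, where the first coordinate $s$ is the logarithm of the radius. Then $\Pi_{\lambda xz}=\partial_s\wedge A+\Lambda$ for a vector field $A$ and a bivector field $\Lambda$ on $S^3$. The Jacobi identity says that $[\Lambda,\Lambda]=0$ and $[A,\Lambda]=0$.

Choose functions $\chi_1(s)$ and $\chi_2(s)$ that equal $1$ for $s\leq0$ and vanish for large $s$, with $\chi_2=1$ near the support of $\chi_1$. Then $\chi_1\partial_s\wedge A+\chi_2\Lambda$ is a compactly supported Poisson structure that agrees with $\Pi_{\lambda xz}$ on the unit ball. By Lemma \ref{lem:arnold}, the germs of $\Pi_1$ and $\Pi_x$ occur at other points of this ball. Every germ of diffeomorphism extends to a diffeomorphism of $\RR^4$, so we obtain the required extensions.

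For the converse, item a) leaves only the last three polynomials of \eqref{eq:list} to be excluded. Let $f$ be one of them, and suppose that the germ of $\Pi_f$ occurs on $M=\RR^4$, equipped with a compactly supported Poisson structure. We show that the modular flow closes up each branch to a sphere.

Let $B\subset M$ be a small closed round ball in the coordinates $(x,z)$. In the three cases, the branches of $\{f=0\}$ are parametrized by
\[
(\tau^3,\tau^2);\qquad (0,\tau),\ (\tau^2,\tau);\qquad (0,\tau),\ (\tau,0),\ (\tau,-\tau).
\]
On each of them $\eta=\pm d\tau/\tau^2$. So the primitive $w=\mp1/\tau$ identifies the $k$-th punctured branch in $B$ with a set $\{|w|\geq R_k\}\subset\CC$. Denote the inverse of this identification by $\iota_k$, and define
\[
F_k\colon\CC\to M,\qquad F_k(w_1+iw_2)=\varphi_{w_1-R_k}\big(\iota_k(R_k+iw_2)\big).
\]

\begin{claim*}
The maps $F_k$ are injective immersions with pairwise disjoint images, and $F_k$ extends $\iota_k$.
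\end{claim*}

\noindent
Transporting the root $V_f$ by the same flow lifts $F_k$ to a map $(F_k,V_k)\colon\CC\to\cR$. We have $\partial F_k/\partial w_1=X$ and $\partial F_k/\partial w_2=Y_{V_k}$. So $F_k$ is an immersion, and $(F_k,V_k)$ sends each piecewise smooth path in $\CC$ to a root path having that path as a development. The same is true of $(\iota_k,V_f)$ on the connected set $\{|w|\geq R_k\}$, and the two maps agree at $w=R_k$. By Corollary \ref{cor:same}, $F_k$ extends $\iota_k$.

Suppose that $F_k(w)=F_l(w')$. The roots $V_k(w)$ and $V_l(w')$ are equal or conjugate. Conjugating the root along a root path conjugates its development. So Corollary \ref{cor:same}, applied to straight segments, gives one of the identities
\[
F_k(w+\zeta)=F_l(w'+\zeta)\qquad\text{or}\qquad F_k(w+\zeta)=F_l(w'+\bar\zeta),
\]
valid for all $\zeta\in\CC$. For large $|\zeta|$, both sides are values of the maps $\iota_k$ and $\iota_l$. These maps are injective, and their images are disjoint if $k\neq l$. Hence $k=l$. The second identity would give $w+\zeta=w'+\bar\zeta$ for all large $\zeta$, which is impossible. The first gives $w=w'$. \hfill$\bigtriangleup$

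\vspace{0.2cm}
Every point of $F_k(\CC)$ is an elliptic zero. The center of $B$ is not one, since $df$ vanishes there. The other zeros in $B$ are exactly the values of the maps $\iota_l$. By the claim, the sets $F_k(\{|w|\leq R_k\})$ are therefore disjoint smoothly embedded discs in $M\setminus\operatorname{int}B$. Their boundaries form the link $\{f=0\}\cap\partial B$.

Now view $M$ inside $S^4$, so that these discs lie in the closed four-ball $S^4\setminus\operatorname{int}B$. It follows that each component of the link is a slice knot, and that all pairwise linking numbers vanish. But up to sign, the linking numbers are $2$ for $x(x-z^2)$ and $1$ for $xz(x+z)$. The link of $x^2-z^3$ is the trefoil, which is not slice \cite{FM}. This contradiction finishes the proof.
\end{proof}

The Fermat polynomials display all three types of behavior, and they supply the case $n=4$ of the first theorem of the introduction.

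\begin{cor}\label{cor:fermat}
Let $f=x^d+z^d$, and consider the germ of $\Pi_f$ at $0\in\RR^4$.
\begin{enumerate}[(i)]
\item For $d=1,2$ it has a compactly supported extension to $\RR^4$.
\item For $d=3$ it occurs on $\CC P^2$, but it has no compactly supported extension to $\RR^4$.
\item For $d\geq4$ it occurs on no closed Poisson manifold.
\end{enumerate}
\end{cor}

\begin{proof}
The polynomial $f$ is reduced, and its order of vanishing $d$ is invariant under equivalence. For $d=1,2,3$, a linear change of coordinates shows that $f$ is equivalent to $x$, $\lambda xz$ and $xz(x+z)$ respectively. No polynomial in \eqref{eq:list} vanishes to order four or more. Now apply Theorem \ref{thm:class}.
\end{proof}

\begin{remark}
The curves in \eqref{eq:list} are the germs of reduced plane cubics. For \emph{holomorphic} Poisson structures on compact complex surfaces, the bound $m\leq2$ is classical, because the pole orders of a zero-free meromorphic one-form on a compact connected Riemann surface add up to at most two. Theorem \ref{thm:class} a) says that passing to arbitrary smooth Poisson structures on closed four-manifolds produces no further reduced germs.
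\end{remark}

\begin{remark}
All our obstructions rely on a modular vector field that is not Hamiltonian near the given point. They do not decide the extension problem for germs whose Hamiltonian vector fields preserve a common volume form.
\end{remark}

\end{document}
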